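# Non-concentration for higher rank actions on tori and solenoids, without entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measures on the circle invariant under ten multiplicatively independent integers obey a uniform non-concentration estimate, with no entropy assumption. It follows that Furstenberg's measure conjecture holds up to any prescribed error for a suitable finitely generated semigroup. For hyperbolic actions of large rank on tori and solenoids, reducible or not, we show that the support of every invariant measure is algebraic. In rank two we show that, for almost all $n$, the number $3^n$ has $n^{1-o(1)}$ nonzero binary digits. The main tool is a quantitative subspace theorem with polynomial dependence on the dimension.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, let $\|x\|$ be the distance to the nearest integer, and put $e(x)=e^{2\pi ix}$ and $\hat\mu(n)=\int e(nx)\,d\mu$. Measures are probability measures unless stated otherwise.

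### Previous results

Furstenberg [Fu] proved that a closed subset of $\mathbb T$ invariant under two multiplicatively independent integers is finite or all of $\mathbb T$. He conjectured that the only non-atomic invariant measure is Lebesgue measure.

- **Positive entropy.** Rudolph [Ru] and Johnson [Jo] proved the conjecture for ergodic measures of positive entropy, and [BLMV] gives effective versions. Einsiedler and Lindenstrauss [EL] proved the general positive entropy theorem on solenoids.
- **Zero entropy.** This case is open; see [Ho]. Even counterexamples with discrete spectrum have not been excluded [BJ]. Einsiedler and Fish [EFi] removed the entropy assumption for semigroups with at least $N^c$ elements below $N$. Such semigroups are never finitely generated.
- **Finite orbits.** Subgroups $H\subset\mathbb F_q^\times$ with $|H|>q^\delta$ equidistribute [BGK]. For $H$ of polylogarithmic size, Konyagin's bound on the normalized exponential sum is $1-c(\log q)^{-1-\varepsilon}$ (see [KS]).
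- **Closed invariant sets.** The irreducible case is due to Berend [Be]. In the reducible case there are results for diagonal actions on $\mathbb T^2$ [MP] and for two copies of a Cartan action [LW], and orbit closures need not be homogeneous [Ma]. The introduction of [EL] points to the "big gap" between the two cases.
- **Digits.** Stewart [St] proved that $3^n$ has $\gg\log n/\log\log n$ nonzero binary digits; see [Bu] for the present state of this problem. I know of no earlier bound of the form $n^c$, even for infinitely many $n$.

### New results

None of the following statements assumes anything about entropy.

**Theorem A.** *Let $\Gamma$ be a multiplicative semigroup of positive integers containing ten multiplicatively independent elements. There is a function $\omega$, with $\omega(\rho)\to0$ as $\rho\to0$, such that every $\Gamma$-invariant measure $\mu$ on $\mathbb T$ satisfies*
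$$\mu\{x:0<\|x\|<\rho\}\le\omega(\rho).$$

**Corollary B.** *For such $\Gamma$:*

1. *The non-atomic invariant measures form a weak-\* compact set. Every limit of distinct ergodic measures, for instance of distinct periodic orbits, is non-atomic.*
2. *For each nonempty open interval $I$ there is $c(I)>0$ such that $\mu(I)\ge c(I)$ for all non-atomic invariant $\mu$, and for all but finitely many ergodic $\mu$.*
3. *There is $c>0$ such that $|\hat\mu(n)|\le1-c$ for all non-atomic invariant $\mu$ and all $n\ne0$. In particular, no $a\in\Gamma\setminus\{1\}$ acts rigidly, or with discrete spectrum, on such a measure.*

**Theorem C** (Furstenberg's conjecture up to $\varepsilon$). *For every $\varepsilon>0$ there is $P$ such that every measure on $\mathbb T$ invariant under all primes $p\le P$ satisfies*
$$|\hat\mu(n)-\mu\{x:nx=0\}|\le\varepsilon\qquad\text{for all }n\neq0 .$$
*In particular, $\left|\sum_{h\in H}e(ah/q)\right|\le\varepsilon|H|$ for every modulus $q$, every subgroup $H\subset(\mathbb Z/q)^\times$ containing these primes, and every $a\not\equiv0 \pmod q$.*

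Next let $\alpha$ be a $\mathbb Z^d$-action by automorphisms of a solenoid $X$. Assume:

**(H)** The dual $\hat X$ is a finitely generated $\mathbb Z[\mathbb Z^d]$-module. For every joint eigenvalue $\zeta:\mathbb Z^d\to\mathbb C^\times$ on $\hat X\otimes\mathbb C$, the image of $\zeta$ has rank at least $11$ and is not contained in the unit circle.

Products and Jordan blocks are allowed, and finite generation is automatic for tori. A *torsion coset* is a set $y+Y$, where $y$ is a torsion point and $Y$ is a closed connected subgroup invariant under a finite index subgroup of $\mathbb Z^d$.

**Theorem D.** *Assume* (H). *Every closed invariant set $F\subset X$ contains a finite union of torsion cosets that carries every invariant measure on $F$. In particular, the support of any invariant measure, and the closure of any union of finite orbits, is a finite union of torsion cosets.*

The last theorem applies already to $\times2,\times3$.

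**Theorem E.** *Let $p_1,\dots,p_d$ be distinct primes, $d\ge2$.*

1. *Let $x$ be irrational and not a Liouville number, and let $I\subset\mathbb T$ be a nonempty open interval. The number of $n\in\{0,\dots,N\}^d$ with $p_1^{n_1}\cdots p_d^{n_d}x\in I$ is $N^{d-o(1)}$. If $d\ge10$, it is at least $cN^d$ for some $c>0$ and all large $N$.*
2. *For every $\varepsilon>0$, the integers $n$ for which $p_2^n$ has at least $n^{1-\varepsilon}$ nonzero digits in base $p_1$ have density one.*

Furstenberg's conjecture itself is not proved here. The thresholds $10$ and $11$ come from the method, and $\omega$ is ineffective.

### Method

The times at which an orbit is near $0$ form disjoint convex cells. We show that the large cells in a ball of radius $R$ have total diameter $O(R)$, except at few scales. For periodically arranged cells, the qualitative form of this is close to the gcd theorem of Bugeaud, Corvaja and Zannier [BCZ].

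To sum over scales, the number of exceptional scales must be polynomial in the number of cells. The interval theorem of Evertse and Ferretti [EFe] carries a factor $2^{2n}$ in dimension $n$, because it passes to an exterior power. In Section 2 we avoid exterior powers by making the auxiliary polynomial vanish along determinantal hypersurfaces.

## 2. A subspace theorem with polynomial dependence on the dimension

Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. Put $s=|S|$ and $K_S=\prod_{v\in S}K_v$, and let $O$ be the ring of $S$-integers. Normalize $|\cdot|_v$ as the module of $K_v$ raised to the power $1/[K:\mathbb Q]$. Then the triangle inequality holds, and
$$\prod_{v\in S}|a|_v\ge1\qquad(a\in O\setminus\{0\}).\tag{1}$$
The ring $O$ is a cocompact lattice in $K_S$. The map $\operatorname{Log}u=(\log|u|_v)_{v\in S}$ sends $O^\times$, with finite kernel, onto a lattice in $\mathcal H=\{t\in\mathbb R^S:\sum t_v=0\}$.

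We write $h$ for the logarithmic Weil height. The height of a subspace is that of its Plücker point. For a polynomial, $\|F\|_1$ is the sum of the absolute values of the coefficients. In Sections 2 and 3, constants $C$ depend only on $K$ and $S$.

A *system of dimension $n$ and size $L$* consists, for each $v\in S$, of:

- linear forms $M_{v,1},\dots,M_{v,n}$ whose coefficient matrix and its inverse have entries in $\{0,\pm1\}$;
- real numbers $c_{v,1},\dots,c_{v,n}\in[-L,L]$.

Put
$$\|x\|_v=\max_i|M_{v,i}(x)|_v\,e^{-c_{v,i}},\qquad\lambda(x)=\sum_{v\in S}\log\|x\|_v .$$
Let $\lambda_k$ be the least real number such that the nonzero $x\in O^n$ with $\lambda(x)\le\lambda_k$ span at least $k$ dimensions over $K$, and let $U_k$ be their span. Call $L$ *$(n,\delta)$-exceptional* if some system of dimension $n$ and size $L$ has an index $k<n$ with
$$\lambda_{k+1}-\lambda_k\ge\delta L\qquad\text{and}\qquad h(U_k)\ge\delta L .$$

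**Theorem 2.1.** *For $n\ge2$ and $0<\delta\le1$, at most $Cn^4\delta^{-2}\log(n/\delta)$ of the numbers $1,2,4,8,\dots$ are $(n,\delta)$-exceptional.*

We use the following consequence of Evertse's form of Roth's lemma [Ev, Theorem 3].

**Roth's lemma.** *There is an absolute constant $c_0\geq 1$ with the following property. Let $m\ge2$ and $d_j/d_{j+1}\ge m^{c_0}$. Let $G\in\mathbb Z[t_1,\dots,t_m]$ be nonzero, of degree at most $d_j$ in $t_j$. Let $\beta_1,\dots,\beta_m$ be algebraic numbers with*
$$d_jh(\beta_j)\ge m^{c_0m}(d_1+\dots+d_m+\log\|G\|_1)\quad\text{for all }j.$$
*Then $\partial^{\mathbf i}G(\beta)\ne0$ for some $\mathbf i$ with $\sum_j i_j/d_j<1$.*

*Proof of Theorem 2.1.* **Step 1: an adapted basis.** This step is a version of Davenport's lemma. Consider a system with $L\ge n$. The standard basis gives $\lambda_n\le sL$, and (1) gives $\lambda_1\ge-s(L+\log n)$. Minkowski's second theorem over $K$ [BV] gives
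$$\sum_i\lambda_i+\sum_{v,i}c_{v,i}\le Cn.$$

Fix $v_0\in S$. Choose independent $f_1,\dots,f_n\in O^n$ with $\lambda(f_l)=\lambda_l$. After multiplying by units, we have $\|f_l\|_v\le C$ for $v\ne v_0$ and $\|f_l\|_{v_0}\le Ce^{\lambda_l}$.

Perform Gaussian elimination over $K_{v_0}$, always pivoting on a coordinate $M_{v_0,i}$ that attains the norm. Renumber the pairs $(M_{v_0,i},c_{v_0,i})$ in the order of the pivots. We obtain vectors $f_l'\in f_l+\sum_{i<l}K_{v_0}f_i$ with
$$M_{v_0,i}(f_l')=0\quad(i<l),\qquad\|f_l'\|_{v_0}\le2^l\|f_l\|_{v_0}.$$
Define $g_l\in O^n$ inductively. Write $f_l'=f_l+\sum_{i<l}a_ig_i$. Choose $a_i'\in O$ within $C$ of $a_i$ at $v_0$ and within $C$ of $0$ at the other places of $S$. Put $g_l=f_l+\sum_{i<l}a_i'g_i$. Since $g_l=f'_l+\sum(a_i'-a_i)g_i$ at $v_0$, induction gives
$$\|g_l\|_v\le C^n\quad(v\ne v_0),\qquad|M_{v_0,i}(g_l)|_{v_0}\le C^ne^{c_{v_0,i}+\min(\lambda_i,\lambda_l)}.$$

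Set $b_{v,i}=c_{v,i}$ for $v\ne v_0$, and $b_{v_0,i}=c_{v_0,i}+\lambda_i$. Then
$$|b_{v,i}|\le CL,\qquad\sum_{v,i}b_{v,i}\le Cn,\qquad|M_{v,i}(g_l)|_v\le C^ne^{b_{v,i}}.\tag{2}$$
If $\lambda_{k+1}-\lambda_k\ge\delta L$, then $g_1,\dots,g_k$ span $U_k$, and
$$|M_{v_0,i}(g_l)|_{v_0}\le C^ne^{b_{v_0,i}-\delta L}\qquad(l\le k<i).\tag{3}$$

**Step 2: the auxiliary polynomial.** The use of the law of large numbers here follows Faltings and Wüstholz [FW]. Let $m=\lceil C_1n^4\delta^{-2}\rceil$, with $C_1$ large. Suppose there are exceptional powers of two $L_1,\dots,L_m$ with
$$L_1\ge m^{C_2m},\qquad L_{j+1}/L_j\ge m^{c_0},\tag{4}$$
where $C_2$ is large. We will reach a contradiction. This leaves $O(m\log m)$ exceptional powers of two, as required.

For each $j$ take a system and an index $k_j$ showing that $L_j$ is exceptional, and put $q_j=n-k_j$. Let $T$ be a large multiple of $2n^3L_m$, and put
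$$d_j=T/L_j,\qquad a_j=d_j/(2n^3),\qquad\mathbf d=\sum_jd_j\le2T/L_1.$$
Let $X_j$ be an $n\times n$ matrix of variables. Its *$v$-coordinates* are the values of the forms $M^{(j)}_{v,i}$ on its columns. They again form a matrix, and we give the entries of row $i$ the weight $b^{(j)}_{v,i}$. Let $\Delta_j$ be the minor of the $v_0$-coordinate matrix on the last $q_j$ rows and the first $q_j$ columns.

Let $\mathcal V$ be the space of rational polynomials that are homogeneous of degree $d_j$ in $X_j$ for each $j$. Put $D=\dim\mathcal V\le n^{2\mathbf d}$.

Among forms of degree $d_j$ in $X_j$, the multiples of $\Delta_j^{a_j}$ have relative dimension
$$\prod_{i=1}^{n^2-1}\Big(1-\frac{q_ja_j}{d_j+i}\Big)\ge\frac12 .$$
Take the products of $\Delta_j^{a_j}$ with monomials, and complete them by monomials to a basis of these forms. The products of these bases form a basis of $\mathcal V$ whose elements have $\|\cdot\|_1\le n^{2\mathbf d}$. At least $D/2$ of its elements are divisible by $\Delta_j^{a_j}$ for at least $m/2$ indices $j$. Call these elements *admissible*.

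Fix $v$ and choose a monomial of $\mathcal V$ in the $v$-coordinates uniformly at random. Its expected weight is
$$E_v=\sum_j\frac{d_j}n\sum_ib^{(j)}_{v,i},$$
and $\sum_vE_v\le C\mathbf d$ by (2). The blocks are independent. In block $j$, the $n^2$ exponents are exchangeable, have constant sum, and each has second moment at most $3d_j^2/n^4$. The weight of that block therefore has variance at most $Cd_j^2L_j^2/n^2=CT^2/n^2$.

By Chebyshev's inequality, for a suitable $C$, at most $D/(4s)$ monomials have weight above $E_v+C\sqrt m\,T/n$. Call them *heavy*.

The absence of heavy monomials at all $v\in S$ imposes at most $D/4$ linear equations on a combination of admissible elements. Their coefficients are integers bounded by $n^{3\mathbf d}$. Siegel's lemma gives a nonzero integer combination $F$ with no heavy monomials and $\|F\|_1\le n^{9\mathbf d}$.

**Step 3: vanishing.** Let $\mathcal Z_j$ be the hypersurface of matrices whose first $q_j$ columns are dependent modulo $U^{(j)}=U^{(j)}_{k_j}$. Select any one entry $t_j$ of each $X_j$. We claim that
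$$\partial_t^{\mathbf i}F=0\ \text{ on }\ \mathcal Z_1\times\dots\times\mathcal Z_m\qquad\text{whenever }\sum_j i_j/d_j<1.\tag{5}$$

Let $G_j$ have columns $g^{(j)}_1,\dots,g^{(j)}_n$. Let $Y_j$ be a matrix of indeterminates, except that its lower left $q_j\times q_j$ block is the product of a generic $q_j\times(q_j-1)$ matrix and a generic $(q_j-1)\times q_j$ matrix. This block is zero if $q_j=1$. Then $G_jY_j$ parametrizes $\mathcal Z_j$.

Substitute $X_j=G_jY_j$ in $F$, adding a new variable $\tau_j$ to the selected entry. The result $\Phi$ has coefficients in $O$. We must show that every coefficient $\gamma$ of $\Phi$ whose $\tau$-exponent is $\mathbf i$ vanishes.

At the place $v$, use the weighted $\ell^1$-norm on polynomials in which $\tau_j$ has size $e^{-C_3L_j}$ and the other indeterminates have size $1$. Here $C_3$ is chosen so that $e^{-C_3L_j}\le e^{b^{(j)}_{v,i}-L_j}$ for all $v,i$. This norm is submultiplicative. By (2), after the substitution each $v$-coordinate of weight $b$ has norm at most $C^ne^b$. Since $F$ has no heavy monomials and $\sum i_jL_j<T$,
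$$\log|\gamma|_v\le E_v+C(\sqrt m\,T/n+n\mathbf d+T).\tag{6}$$

At $v_0$ we can do better. Split each coordinate in the last $q_j$ rows as $Z'+Z''$, where $Z'$ is the contribution of the $g^{(j)}_l$ with $l>k_j$. By (3), $Z''$ has norm at most $C^ne^{b-\delta L_j}$.

Replace $Z'+Z''$ by $Z'+\sigma_jZ''$, where $\sigma_j$ is a new variable of size $e^{\delta L_j}$. The norm bound behind (6) still holds. The minor $\Delta_j$ vanishes at $\sigma_j=0$, because the block of $Y_j$ is singular. So every monomial of the new polynomial is divisible by $\sigma_j^{a_j}$ for at least $m/2$ indices $j$. Setting all $\sigma_j=1$ therefore improves (6) at $v_0$ by $m\delta T/(4n^3)$.

Sum over $v$, using $n\mathbf d\le T$ and $\sqrt m\ge n$:
$$\sum_{v\in S}\log|\gamma|_v\le\frac{C\sqrt m\,T}{n}-\frac{m\delta T}{4n^3}.$$
This is negative if $C_1$ is large. By (1), $\gamma=0$, which proves (5).

**Step 4: Roth's lemma.** Fix $j$ and suppress it. Choose standard basis vectors $e_{i_1},\dots,e_{i_q}$ that form a basis of $K^n/U$. Express the other standard basis vectors in this basis. This uses $kq\le n^2/4$ coefficients, and the sum of their heights is at least $h(U)-\log n!$. By (4), one coefficient $\beta$ has $h(\beta)\ge\delta L/n^2$. Say it is the coefficient of $e_{i_q}$ in the standard vector $e'$.

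Consider the line of matrices with columns
$$e_{i_1},\dots,e_{i_{q-1}},\ e'+te_{i_q},\ 0,\dots,0.$$
Take the varying entry $t$ as the selected entry. Let $y$ denote the other entries minus their values on this line. Then $\mathcal Z$ has an equation $A(y)+tB(y)=0$ with $A(0)=\beta$ and $B(0)=1$. So it contains the graph $t=\varphi(y)$ of a rational function regular at $0$, with $\varphi(0)=-\beta$.

Do this for every $j$, and write $F=\sum_\nu y^\nu F_\nu(t_1,\dots,t_m)$. Choose $\nu$ of least total degree with $F_\nu\ne0$. By (5), $(\partial_t^{\mathbf i}F)(\varphi(y),y)=0$. Taking the coefficient of $y^\nu$ gives
$$\partial^{\mathbf i}F_\nu(-\beta_1,\dots,-\beta_m)=0\qquad\text{whenever }\sum_j i_j/d_j<1.$$
But $\log\|F_\nu\|_1\le20(T/L_1)\log n$, while $d_jh(\beta_j)\ge\delta T/n^2$. By (4), this contradicts Roth's lemma if $C_2$ is large. ∎

## 3. A packing inequality

The next lemma handles linear relations among approximants. Its proof uses Narayanan's principal partitions [Na].

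**Lemma 3.1.** *Let $\operatorname{rk}$ be a matroid rank function on a finite set $I$, in which singletons have rank $1$ and pairs have rank $2$. Put $\dim J=\max(\operatorname{rk}J-1,0)$. There are numbers $\kappa_J\ge0$ such that*
$$\sum_{J\subset I}\kappa_J\dim(J\cap T)\ge|T|-1$$
*for all nonempty $T\subset I$, with equality for $T=I$.*

*Proof.* For $z>0$ and $J\neq\emptyset$, put $f(J)=z\dim J-(|J|-1)$. This function is submodular on intersecting pairs. Call a partition of $T$ *optimal* if it minimizes the sum of $f$ over its blocks.

The minimum is piecewise linear in $z$. It equals $1-|T|$ at $z=0$ and $0$ at $z=|I|$. For almost every $z$, its derivative is $\sum_{Q\in\mathcal Q_z}\dim Q$, where $\mathcal Q_z$ is any optimal partition of $T$. Hence
$$\int_0^{|I|}\sum_{Q\in\mathcal Q_z}\dim Q\,dz=|T|-1.\tag{7}$$

Let $\mathcal P_z$ be an optimal partition of $I$ with the fewest blocks, chosen piecewise constant in $z$. Suppose $Q\in\mathcal Q_z$ meets exactly the blocks $J_1,\dots,J_p$ of $\mathcal P_z$. Submodularity and the optimality of $\mathcal Q_z$ give
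$$f\Big(\bigcup_aJ_a\Big)\le\sum_af(J_a)+f(Q)-\sum_af(Q\cap J_a)\le\sum_af(J_a).$$
So $p=1$, by the choice of $\mathcal P_z$.

Merging blocks of $\mathcal Q_z$ cannot lower the sum of $f$. Hence the dimension of a union of its blocks is at least the sum of their dimensions. It follows that
$$\sum_{Q\in\mathcal Q_z}\dim Q\le\sum_{J\in\mathcal P_z}\dim(J\cap T).$$
Let $\kappa_J$ be the measure of $\{z\in(0,|I|):J\in\mathcal P_z\}$, and apply (7). For $T=I$, take $\mathcal Q_z=\mathcal P_z$. ∎

**Theorem 3.2.** *Let $A\ge2$. All but $CA^8\log A$ powers of two $L$ have the following property. Let $\xi\in K_S$, let $r_i\in O$ $(i\in I)$ be distinct, and let $w_{i,v}\in[-L,L]$ satisfy*
$$|\xi_v-r_i|_v\le e^{-w_{i,v}},\qquad\ell_i:=\sum_{v\in S}w_{i,v}\ge L/A.$$
*Then $\sum_i\ell_i\le2sL$.*

*Proof.* Put $\ell=L/A$, $n=\lceil2sA\rceil$ and $\delta=1/(16snA)$. Discard those $L$ that are $(n,\delta)$-exceptional or have $\ell<100sn^2$. By Theorem 2.1, at most $CA^8\log A$ values are discarded.

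Any $n+1$ indices would already violate the conclusion, so we may assume $2\le|I|\le n+1$. Repeat one of the pairs $(r_i,w_i)$ to enlarge the index set to $\{0,\dots,n\}\supset I$. Identify $K^n$ with $\{x\in K^{n+1}:x_0=0\}$.

Let $i(v)$ maximize $w_{i,v}$. Consider the system with forms $x_i-x_{i(v)}$ and numbers $c_{v,i}=-w_{i,v}$, for $i\ne i(v)$. The vector $\mathbf r=(r_i-r_0)_i$ has $\lambda(\mathbf r)\le s\log2<\ell/8$.

Some subinterval of $(\ell/8,\ell/4)$ of length $\ell/(16n)$ contains no $\lambda_k$. Let $U$ be the span of the vectors of $O^n$ whose $\lambda$ lies below this subinterval. Then $\mathbf r\in U$. Since $L$ is not exceptional, $h(U)\le\ell/(16s)$. This also holds if $U=K^n$. The space $\tilde U=U+K\mathbf 1\subset K^{n+1}$ has height at most $h(U)+\log(n+1)$.

For $J\subset I$, let $\operatorname{rk}J$ be the dimension of the projection of $\tilde U$ to $K^J$. Lemma 3.1 applies, because $\mathbf 1,\mathbf r\in\tilde U$ and the $r_i$ with $i\in I$ are distinct. Put $T_v(t)=\{i\in I:w_{i,v}>t\}$ and
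$$W_v(J)=-L\dim J+\int_{-L}^L\dim(J\cap T_v(t))\,dt.$$
We claim that
$$\sum_vW_v(J)\le\tfrac12\ell\dim J.\tag{8}$$

We may assume $k=\dim J\ge1$. Choose $y_1,\dots,y_k\in U\cap O^n$ with $\lambda(y_a)\le\ell/4$ such that $\mathbf 1,y_1,\dots,y_k$ project to a basis of the projection of $\tilde U$. For a matroid basis $B$ of $J$, let $D_B\in O\setminus\{0\}$ be the minor of these vectors on the rows $B$.

Let $B_v$ be the basis of $J$ chosen greedily in decreasing order of $w_{i,v}$. Then $W_v(J)$ is the sum of its weights with the largest one omitted. Subtract $(y_a)_{i(v)}\mathbf 1$ from each $y_a$ and expand the determinant. This gives
$$|D_{B_v}|_v\le(n+1)!\,e^{-W_v(J)}\prod_a\|y_a\|_v .$$
Now fix one basis $B$ of $J$. Up to sign, $D_B/D_{B_v}$ is a ratio of two Plücker coordinates of $\tilde U$. Hence $|D_B|_v\le e^{h(\tilde U)}|D_{B_v}|_v$. Applying (1) to $D_B$ gives
$$\sum_vW_v(J)\le k\ell/4+s\big(h(\tilde U)+\log(n+1)!\big)\le k\ell/2,$$
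which is (8).

Multiply (8) by $\kappa_J$ and sum over $J$. By Lemma 3.1,
$$\sum_J\kappa_JW_v(J)\ge-L(|I|-1)+\int_{-L}^L(|T_v(t)|-1)_+\,dt=\sum_{i\in I}w_{i,v}-\max_iw_{i,v}.$$
Therefore $\sum_i\ell_i-sL\le\frac12\ell(|I|-1)\le\frac12\sum_i\ell_i$. ∎

We now restate this geometrically. The *cells* of $x=\xi+O\in K_S/O$ are the closed convex sets
$$P_r=\{t\in\mathcal H:\ e^{t_v}|\xi_v-r|_v\le1/4\ \text{ for all }v\in S\},\qquad r\in O.$$
They form a locally finite family, and they are disjoint by (1). For an affine subspace $E\subset\mathcal H$, the sets $P_r\cap E$ are the *$E$-cells*.

**Corollary 3.3.** *For each $A\ge2$, all but $CA^8\log A$ powers of two $R$ have the following property. For every $x$, every $E$ and every ball $B\subset E$ of radius $R$,*
$$\sum_P\min(\operatorname{diam}P,R)\le CR,\tag{9}$$
*where $P$ runs over the $E$-cells that meet $B$ and have diameter at least $R/A$.*

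*Proof.* Choose $u\in O^\times$ with $\operatorname{Log}u$ within $C$ of the centre of $B$. In each such cell choose $t\in B$, and a point $t'$ at distance $\frac12\min(\operatorname{diam}P,R)$ from $t$. Put $w_v=\max(t_v,t_v')-\log|u|_v$. Then $|u\xi_v-ur|_v\le e^{-w_v}$, and
$$\sum_vw_v=\tfrac12\sum_v|t_v-t'_v|\ge\tfrac14\min(\operatorname{diam}P,R).$$
Also $|w_v|\le C'R$ for a fixed power of two $C'$. Apply Theorem 3.2 to $u\xi$, with $L=C'R$ and with $4C'A$ in place of $A$. ∎

## 4. Non-concentration

Call $(A,R)$ *good* if it has the property in Corollary 3.3. For $j\ge0$, let $A_j$ be the largest power of two $A\le2^j$ such that $(A',A'2^j)$ is good for all powers of two $A'$ with $2\le A'\le A$. The value $A_j=1$ is allowed.

At most $CA^8\log(2A)$ indices $j$ have $A_j=A$. So the numbers $\varepsilon_j=A_j^{-9}$ satisfy
$$\sum_j\varepsilon_j<\infty.\tag{10}$$
This is where the polynomial bound in Theorem 2.1 is needed.

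**Lemma 4.1.** *Let $\dim E\ge10$ and $b\geq1$. Let $\Omega_j(b)\subset E$ be the union of the $b2^j$-neighbourhoods of the $E$-cells with diameter in $[2^j,2^{j+1})$. For every $x$, this set occupies a proportion at most $C_b(\varepsilon_j+2^j/R)$ of any ball of radius $R$ in $E$.*

*Proof.* We may assume $\min(A_j,R/2^j)\ge2$. Let $A$ be the largest power of two not exceeding this minimum, and put $k=\dim E$. Cover the $b2^j$-neighbourhood of the ball by $C_b(R/(A2^j))^k$ balls of radius $A2^j$. By (9), each meets at most $CA$ of the cells in question. Each such cell contributes volume at most $C_b2^{jk}$. The proportion is thus at most $C_bA^{1-k}\le C_bA^{-9}$. ∎

Define
$$|x|_t=\min_{r\in O}\max_{v\in S}e^{t_v}|\xi_v-r|_v,\qquad|x|=|x|_0.$$
Then $|ux|=|x|_{\operatorname{Log}u}$ and $|x|_{t'}\le e^{|t-t'|}|x|_t$. So if $|x|_t<\rho$ with $\rho$ small, then $t$ lies in an $E$-cell of diameter at least $\log(1/4\rho)$. Summing Lemma 4.1 over $j$ and using (10) gives the following.

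**Lemma 4.2.** *There is a function $\omega_0$, depending only on $K$ and $S$, with $\omega_0(\rho)\to0$ as $\rho\to0$ and with the following property. Let $\dim E\ge10$, and let $B\subset E$ be a ball of radius $R$ that meets no $E$-cell of diameter greater than $\eta R$. Then the proportion of $t\in B$ with $|x|_t<\rho$ is at most $\omega_0(\rho)+C\eta$.*

Now let $\Gamma\subset O^\times$ be a group of rank at least $10$. Assume it is *hyperbolic*, meaning that $|\Gamma|_v\ne\{1\}$ for each $v\in S$. Let $E$ be the real span of the lattice $\operatorname{Log}\Gamma$. Constants may now depend on $\Gamma$. Call $x$ *tame* if the largest diameter of an $E$-cell meeting $B(0,R)$ is $o(R)$ as $R\to\infty$.

**Theorem 4.3.** *For every $\Gamma$-invariant measure $\mu$ on $K_S/O$, almost every $x\ne0$ is tame, and*
$$\mu\{0<|x|<\rho\}\le C\omega_0(3\rho).$$

*Proof.* If $x$ has an unbounded cell, then $x$ lies in the image of $\{\xi:\xi_v=0\}$ for some $v$. This subspace injects into $K_S/O$. So the restriction of $\mu$ to its image lifts to a finite measure invariant under the linear action of $\Gamma$. By hyperbolicity and Poincaré recurrence, that measure is carried by $0$. Thus almost every $x\ne0$ has only bounded cells.

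The cells of $ux$ are those of $x$ translated by $-\operatorname{Log}u$. The number of lattice points in $\Omega_j(b)\cap B(0,R)$ is at most $C$ times the volume of $\Omega_j(b+1)\cap B(0,R+1)$. Average over the lattice points in $B(0,R)$, use invariance, and let $R\to\infty$. Lemma 4.1 gives
$$\mu\{x:0\in\Omega_j(b)\}\le C_b\varepsilon_j.$$
By (10) and Borel–Cantelli, for almost every $x$ and every integer $b$, we have $0\in\Omega_j(b)$ for only finitely many $j$. This proves tameness.

If $|ux|<\rho$, then $|x|_t<3\rho$ for all $t$ within distance $1$ of $\operatorname{Log}u$. For tame $x$, Lemma 4.2 therefore bounds the upper density of such lattice points by $C\omega_0(3\rho)$. Integrate over $x\ne0$, using invariance and Fatou's lemma. ∎

*Proof of Theorem A.* Let $a_1,\dots,a_{10}\in\Gamma$ be independent, with product $a$. Take $K=\mathbb Q$ and $S=\{\infty\}\cup\{p:p\mid a\}$. Then
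$$K_S/O=\Big(\mathbb R\times\prod_{p\mid a}\mathbb Z_p\Big)\Big/\mathbb Z$$
is the inverse limit of $\mathbb T$ under multiplication by $a$. The unique $a$-invariant lift of $\mu$ is invariant under the hyperbolic group $\langle a_1,\dots,a_{10}\rangle$.

If $\tilde x$ lies over a point with $0<\|x\|<\rho$, then $0<|a^k\tilde x|\le\max(a^k\rho,2^{-k})$. Choose $k$ with $a^k\asymp\rho^{-1/2}$ and apply Theorem 4.3. ∎

*Proof of Corollary B.* (1) Let $\mu_k\to\mu$, where the $\mu_k$ are non-atomic, or are distinct and ergodic. Fix $q\ge1$. Only finitely many ergodic measures charge $\{qx=0\}$, so $\mu_k\{qx=0\}=0$ for large $k$. Theorem A, applied to the image of $\mu_k$ under $x\mapsto qx$, gives $\mu_k\{\|qx\|<\rho\}\le\omega(\rho)$. Hence $\mu\{qx=0\}=0$. Every atom of an invariant measure is rational, so $\mu$ is non-atomic.

(2) Otherwise (1) produces a non-atomic invariant $\mu$ with $\mu(I)=0$. Its support contradicts Furstenberg's theorem.

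(3) Let $\nu$ be the law of $n(x-x')$ under $\mu\times\mu$. It is invariant and non-atomic, and $|\hat\mu(n)|^2=\int\cos(2\pi y)\,d\nu$. Choosing $\rho$ with $\omega(\rho)\le\frac12$ gives the bound. Discrete spectrum implies rigidity, and rigidity of $a$ would give $\hat\mu(a^k-1)\to1$ along a sequence of $k\geq1$. ∎

*Proof of Theorem C.* After pushing forward by $n$ and removing the atom at $0$, we may assume $n=1$ and $\mu\{0\}=0$. Let $\omega$ be the function from Theorem A for the first ten primes, and let $P\ge29$. Since $\mu$ is invariant under every $k\le P$,
$$|\hat\mu(1)|=\Big|\int\frac1P\sum_{k=1}^Pe(kx)\,d\mu\Big|\le\omega(\rho)+\frac1{2P\rho}.$$
Choose $\rho$ first and then $P$. ∎

## 5. Reducible actions: proof of Theorem D

We use two results of Einsiedler and Lindenstrauss.

- **[EL, Lemma 4.3].** After passing to a finite index subgroup of $\mathbb Z^d$, every closed connected subgroup invariant under a finite index subgroup is invariant.
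- **[EL, Theorem 1.3].** Suppose the action has no virtually cyclic factors, as is the case under (H). Then every ergodic measure is a finite average of $\mathbb Z^d$-translates of a measure $\mu_1$ invariant under a finite index subgroup $\Lambda$. The measure $\mu_1$ is invariant under translation by a closed $\Lambda$-invariant subgroup $G_1$, and its image in $X/G_1$ has zero entropy for every element of $\Lambda$.

Hypothesis (H) passes to finite index subactions, to connected invariant subgroups and to quotients. Passing to a finite index subaction only adds invariant measures. So we may assume the conclusion of the first result.

Every closed invariant subgroup has finitely many components. Indeed, the torsion of its dual has bounded exponent because $\hat X$ is Noetherian, and it is then finite because $\hat X$ has finite rank. Each component contains a torsion point, since the identity component is divisible.

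**Test maps.** For a joint eigenvalue $\zeta$, let $K=\mathbb Q(\zeta(\mathbb Z^d))$, and let $S$ be the set of places where $\zeta$ is not unitary. By (H), $S$ contains the archimedean places, and $\zeta(\mathbb Z^d)$ is hyperbolic of rank at least $11$. A *test map* is a continuous surjective homomorphism $q:X\to K_S/O$ with $q(\alpha^nx)=\zeta(n)q(x)$. There are countably many test maps, and the kernel of each is a finite union of proper torsion cosets.

Conversely, every proper torsion coset $y+Y$ lies in such a kernel. To see this, note that $Y^\perp\otimes\mathbb Q$ contains a simple submodule, which is one of the fields $K$. The dual of $K_S/O$ is a fractional $O$-ideal. It is finitely generated over $\mathbb Z[\zeta(\mathbb Z^d)]$, since $O$ is the integral closure of that ring. So an integer multiple of it lies in $Y^\perp$. Dualize this inclusion and multiply by the order of $y$.

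Call an invariant measure *diffuse* if it vanishes on all proper torsion cosets, or equivalently on the kernels of all test maps.

**Proposition 5.1.** *If $X\ne0$ and $\mu$ is diffuse, then $F=\operatorname{supp}\mu$ carries a diffuse measure with positive entropy for some $\alpha^n$.*

*Proof.* We follow Furstenberg's idea of expanding the difference of two nearby points.

By Theorem 4.3 and Egorov's theorem, there is a set $F_0\subset F$ of positive measure such that, for each test map $q$, the points of $q(F_0)$ are uniformly tame. Fix a test map $q_0$, with data $\zeta,K,S$. The image of $\mu$ under $q_0$ is non-atomic, since an atom would be periodic and hence torsion. So there are $x_k,x_k'\in F_0$ such that $q_0(x_k-x_k')$ is represented by $y_k\in K_S$ with $y_k\ne0$ and $y_k\to0$.

Let $\chi_v$ be the linear extension of $\log|\zeta(\cdot)|_v$ to $\mathbb R^d$. Consider the polyhedron
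$$\Pi_k=\{t:\ e^{\chi_v(t)}|y_k|_v\le1\text{ for all }v\in S\}.$$
Its boundary is at a finite distance $R_k\to\infty$ from $0$. The part of the boundary in $B(0,2R_k)$ has area $\gg R_k^{d-1}$. So one of the at most $|S|$ convex facets contains a $(d-1)$-dimensional ball $D_k\subset B(0,2R_k)$ of radius $\gg R_k$. After passing to a subsequence, this facet belongs to a fixed place $v$.

Let $N_k$ be the set of lattice points within $\sqrt d$ of $D_k$, so that $|N_k|\asymp R_k^{d-1}$. Let $\nu$ be a limit of the laws of
$$(\alpha^nx_k,\ \alpha^nx_k',\ \zeta(n)y_k),\qquad n\text{ uniform in }N_k.$$
It is compactly supported on triples $(x,x',y)\in F\times F\times K_S$ with $q_0(x-x')=y+O$ and $|y|_v\asymp1$.

*Claim 1. For each test map $q$, uniformly in $n'\in\mathbb Z^d$,*
$$\nu\{|q(\alpha^{n'}x)|<\rho\}\le C_q\,\omega_0(C_q\rho),\tag{11}$$
*and likewise for $x'$. Here $\omega_0$ is taken for the field and places of $q$.*

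Let $\zeta_q$ be the eigenvalue of $q$. The linear extension of $\operatorname{Log}\zeta_q$ has rank at least $11$, and so has rank at least $10$ on $\ker\chi_v$. It sends normalized volume on $D_k+n'$ to a measure bounded by $C_q$ times normalized volume on a ball of radius $\asymp R_k$. This ball lies in an affine subspace of dimension at least $10$. By uniform tameness, Lemma 4.2 applies to it with $\eta\to0$ as $k\to\infty$. Comparing lattice points with volume gives (11), because the set in (11) is open.

*Claim 2. There is $\kappa>0$ with $\nu\{|y_v-z|_v<\rho\}\le C\rho^\kappa$ for all $z\in K_v$ and $\rho>0$.*

A subgroup of $K_v^\times$ of rank at least two is not discrete. So the closure of $\zeta(\mathbb Z^d)$ contains a real or $p$-adic one-parameter group. Hence there are $\gg\rho^{-\kappa}$ vectors $n_i$ with $|\chi_v(n_i)|\le1$ whose values $\zeta(n_i)$ are $C\rho$-separated in $K_v$. The sets
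$$n_i+\{n\in N_k:|\zeta(n)y_{k,v}-z|_v<\rho\}$$
are then disjoint. For large $k$ they lie in a slab of bounded width and radius $3R_k$, which contains $O(R_k^{d-1})$ lattice points. This proves Claim 2.

Choose $n_0$ with $\chi_v(n_0)>0$ and $\chi_{v'}(n_0)\ne0$ for all $v'\in S$. Then $\zeta(n_0)$ is expansive on $K_S/O$. Let $\sigma$ be the law of $q_0(x-x')$ under $\nu$.

A Bowen ball of length $N$ and small radius confines $y_v$ to boundedly many balls of radius $e^{-N\chi_v(n_0)}$. By Claim 2, its $\sigma$-measure is at most $Ce^{-\kappa'N}$, with $\kappa'>0$. By the standard argument in the proof of the variational principle [Wa, Theorem 8.6], every limit of the Cesàro averages of $\sigma$ under $\zeta(n_0)$ has entropy at least $\kappa'$.

Now average the law of $(x,x')$ along $\alpha^{n_0}$ and take a limit. Then average over large cubes in $\mathbb Z^d$ and take a limit again. This gives an invariant measure on $F\times F$.

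The entropy of $\zeta(n_0)$ is affine, upper semicontinuous and unchanged by $\mathbb Z^d$-translation. So the factor $q_0(x-x')$ still has entropy at least $\kappa'$. Therefore one of the two marginals has positive entropy. The bound (11) survives averages and limits, so both marginals are diffuse. ∎

**Proposition 5.2.** *Every diffuse measure has full support.*

*Proof.* We use induction on $\dim X$, the case $X=0$ being trivial. By Proposition 5.1 and ergodic decomposition, the support carries an ergodic diffuse measure of positive entropy. Apply [EL, Theorem 1.3] to it.

The group $G_1$ is infinite, since a finite extension preserves entropy. So its identity component $G$ is nontrivial. The image of $\mu_1$ in $X/G$ is diffuse for the $\Lambda$-action, and has full support by induction. Since $\mu_1$ is $G$-invariant, it has full support too. ∎

*Proof of Theorem D.* We use induction on $\dim X$. We may assume $F\ne X$.

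Suppose that for every finite set of test maps, some ergodic measure on $F$ vanishes on all their kernels. Let the finite sets increase to the set of all test maps, and take a limit of these measures. By Theorem 4.3 the limit is diffuse. This contradicts Proposition 5.2.

The kernels are invariant, so each has measure $0$ or $1$ for an ergodic measure. Hence finitely many kernels carry all ergodic measures on $F$, and therefore all invariant measures on $F$. They form a finite union of proper torsion cosets $y_i+Y_i$. Apply the induction hypothesis to $(F-y_i)\cap Y_i$, using a finite index subgroup that fixes $y_i$. ∎

## 6. Individual orbits: proof of Theorem E

Take $K=\mathbb Q$, $S=\{\infty,p_1,\dots,p_d\}$ and $\xi=(x,0,\dots,0)$ with $x$ real. Identify $\mathcal H$ with $\mathbb R^d$ so that $\operatorname{Log}\prod p_i^{n_i}$ corresponds to $n$. Write points as $(a,b)\in\mathbb R\times\mathbb R^{d-1}$, and call a line with $b$ fixed a *row*. Every cell has the form
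$$\{a\ge a_0,\quad b\ge b_0,\quad a+\gamma\cdot b\le a_1\},\qquad\gamma_i=\log p_{i+1}/\log p_1,$$
where the bounds may be infinite. Put $g=1+\sum\gamma_i$, and let $Z$ be the complement of the union of the cells. We record three facts.

1. A segment that misses $Z$ lies in one cell, by connectedness.
2. If $(a,b)\in Z$ and $b'\le b$, then row $b'$ meets $Z$ within $[a,a+\gamma\cdot(b-b')]$. Indeed, a cell containing that segment would contain $(a,b)$.
3. If $t\in Z$ and $u=\prod p_i^{\lfloor t_i\rfloor-2}$, then $\|ux\|>c_1:=(4\prod p_i^3)^{-1}$. Otherwise $t$ would lie in the cell of $m/u$, where $m$ is the integer nearest to $ux$.

The proof of the next lemma is related to Wesler's argument on packings [We].

**Lemma 6.1.** *For each $\varepsilon>0$ there is $c>0$ such that the following holds for all $A\ge2$, all $R\ge R_*(A)$ and all $(a,b)\in Z$. For all but a proportion $\varepsilon$ of $b'\in b-[0,R]^{d-1}$, the window $W=[a-R,a+gR]$ on row $b'$ contains an interval of length $cR$ that meets no cell of diameter at least $R/A$.*

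*Proof.* Consider the cells $P$ of diameter at least $R/A$ that meet $W\times(b-[0,R]^{d-1})$. Put $\sigma_P=\min(\operatorname{diam}P,R)$. For large $R$, Corollary 3.3 gives $\sum\sigma_P\le CR$, with $C$ independent of $A$.

A random row meets $P$ with probability at most $\sigma_P/R$. So there are $M\geq1$ and $\theta>0$, independent of $A$ and $R$, such that with probability at least $1-\varepsilon$:

- the row meets at most $M$ of these cells;
- $b_1'\ge b_{0,1}(P)+\theta\sigma_P$ for each such $P$ that it meets.

Fix such a row. Lowering $b_1'$ leaves the left endpoint of a cell fixed and moves its right endpoint to the right. The cells stay disjoint. Hence two of our cells $P,P'$ are separated on the row by at least $\theta'\min(\sigma_P,\sigma_{P'})$, where $\theta'=\min(\gamma_1\theta,1)$.

Let $\eta=\theta'/(2M)$. For some $\sigma=\eta^iR$ with $0\le i\le M$, none of our cells on the row has $\sigma_P\in[\eta\sigma,\sigma)$. By fact 2, the row contains a point of $Z$ in $W$ at distance at least $R$ from the ends of $W$. The cells with $\sigma_P\ge\sigma$ leave free an interval of length at least $\theta'\sigma$ containing this point. The remaining cells, at most $M$ in number, cover at most half of that interval. So a free interval of length $\theta'\eta^MR/(2M+2)$ remains. ∎

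**Lemma 6.2.** *Let $\varepsilon>0$, let $R$ be large, and let $(a,b)\in Z$. For all but a proportion $\varepsilon$ of $b'\in b-[0,R]^{d-1}$, row $b'$ contains at least $R^{1-\varepsilon}$ points of $Z$ that are $1$-separated and lie in $[a-2gR,a+2gR]$.*

*Proof.* Put $\varepsilon'=\varepsilon^2/10$, let $c$ be the constant of Lemma 6.1 for $\varepsilon'$, and take $A$ large. Put $R_i=R/A^i$. Let $k$ be the last index with $R_k\ge\max(R_*(A),1)$.

Start at $b^{(0)}=b$, and choose $b^{(i+1)}$ uniformly in $b^{(i)}-[0,R_i]^{d-1}$. Let $N_i$ be the largest number of $R_i$-separated points of $Z$ on row $b^{(i)}$ within distance $g(R_0+\dots+R_{i-1})$ of $a$. Thus $N_0=1$.

From these $N_i$ points, keep at least $N_i/C$ that are $3gR_i$-separated. By fact 2, each yields at least one point on the next row. By Lemma 6.1 and fact 1, each yields $\lfloor cA/2\rfloor$ points that are $R_{i+1}$-separated, with probability at least $1-\varepsilon'$. By Markov's inequality, at least half of them do so with probability at least $1-2\varepsilon'$. For large $A$ it follows that
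$$\mathbb E\log N_{i+1}\ge\mathbb E\log N_i+(1-3\varepsilon')\log A.$$

Hence $\mathbb E\log N_k\ge(1-3\varepsilon')\log R-O(1)$, while always $N_k\le CR$. By Markov's inequality again, $N_k<R^{1-\varepsilon}$ has probability at most $\varepsilon/2$ for large $R$. Finally, the law of $b^{(k)}$ is within $O(1/A)$ of the uniform law on $b-[0,R]^{d-1}$ in total variation. ∎

*Proof of Theorem E(1).* By Furstenberg's theorem, the points whose orbit avoids $I$ form a finite set of rationals. Let $M$ be a common denominator. By compactness, each $y$ with $\|My\|\ge c_1$ is sent into $I$ by one of finitely many elements of the semigroup. So, by fact 3, it suffices to count the unit lattice cubes in $[2,N-C]^d$ that meet the set $Z$ of $Mx$.

Consider the diagonal segment from $\lceil\kappa N\rceil\mathbf 1$ to $(N/2)\mathbf 1$, and put $u=\prod p_i$. If this segment lay in the cell of $r$, then
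$$u^{\lceil\kappa N\rceil}r\in\mathbb Z\qquad\text{and}\qquad|Mx-r|\le u^{-N/2}.$$
Since $x$ is irrational and not Liouville, this is impossible for a small fixed $\kappa$ and all large $N$. So the segment meets $Z$. Apply Lemma 6.2 at such a point with $R=\kappa N/(10g)$. This gives $\gg N^{d-\varepsilon}$ cubes.

Now let $d\ge10$, and apply Lemma 6.1 at the same point with $\varepsilon=\frac12$. A proportion $c'>0$ of the box $W\times(b-[0,R]^{d-1})$ lies in no cell of diameter at least $R/A$, and $c'$ does not depend on $A$.

By Lemma 4.1 and (10), the cells with diameter in $[D,R/A)$ cover a proportion less than $c'/2$, provided $D$ and $A$ are large constants. By fact 1, each remaining point is within distance $D$ of $Z$. This gives $\gg N^d$ cubes. ∎

*Proof of Theorem E(2).* Take $d=2$ and $x=1$. On each row $b\ge2$, the cell of $r=1$ contains all points with $a\ge2$, and the cell of $r=0$ contains all points with $a$ sufficiently negative. So the row meets $Z$, and only at points with $a<2$.

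For such a point put $n=\lfloor b\rfloor-2$ and $k=2-\lfloor a\rfloor\ge1$. Fact 3 says that $\|p_2^n/p_1^k\|>c_1$. Hence $p_2^n$ has a nonzero base $p_1$ digit in one of the positions $k-C,\dots,k-1$.

Apply Lemma 6.2 with $b=2N+2$ and $R=N$. For all but $\varepsilon N$ integers $n\in[N,2N)$, the number $p_2^n$ has $\gg N^{1-\varepsilon}$ nonzero digits. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## References

- [Be] D. Berend, *Multi-invariant sets on tori*, Trans. Amer. Math. Soc. 280 (1983).
- [BV] E. Bombieri, J. Vaaler, *On Siegel's lemma*, Invent. Math. 73 (1983).
- [BGK] J. Bourgain, A. Glibichuk, S. Konyagin, *Estimates for the number of sums and products and for exponential sums in fields of prime order*, J. London Math. Soc. 73 (2006).
- [BLMV] J. Bourgain, E. Lindenstrauss, P. Michel, A. Venkatesh, *Some effective results for ×a×b*, Ergodic Theory Dynam. Systems 29 (2009).
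- [Bu] Y. Bugeaud, *On the binary representation of powers of 3*, arXiv:2608.23017.
- [BCZ] Y. Bugeaud, P. Corvaja, U. Zannier, *An upper bound for the G.C.D. of aⁿ−1 and bⁿ−1*, Math. Z. 243 (2003).
- [BJ] P. Burton, K. Juschenko, *Entropic rates from eigenfunction structure for ×2×3*, arXiv:2610.04745.
- [EFi] M. Einsiedler, A. Fish, *Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on 𝕋*, Ergodic Theory Dynam. Systems 30 (2010).
- [EL] M. Einsiedler, E. Lindenstrauss, *Rigidity properties for commuting automorphisms on tori and solenoids*, Ergodic Theory Dynam. Systems 42 (2022).
- [Ev] J.-H. Evertse, *An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995).
- [EFe] J.-H. Evertse, R. Ferretti, *A further improvement of the Quantitative Subspace Theorem*, Ann. of Math. 177 (2013).
- [FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).
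- [Fu] H. Furstenberg, *Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation*, Math. Systems Theory 1 (1967).
- [Ho] M. Hochman, *Dense ×b-orbits from ×a-invariant sets and measures, in zero entropy*, arXiv:2609.21481.
- [Jo] A. Johnson, *Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers*, Israel J. Math. 77 (1992).
- [KS] S. Konyagin, I. Shparlinski, *Character Sums with Exponential Functions and their Applications*, Cambridge Univ. Press, 1999.
- [LW] E. Lindenstrauss, Z. Wang, *Topological self-joinings of Cartan actions by toral automorphisms*, Duke Math. J. 161 (2012).
- [Ma] F. Maucourant, *A nonhomogeneous orbit closure of a diagonal subgroup*, Ann. of Math. 171 (2010).
- [MP] D. Meiri, Y. Peres, *Bi-invariant sets and measures have integer Hausdorff dimension*, Ergodic Theory Dynam. Systems 19 (1999).
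- [Na] H. Narayanan, *The principal lattice of partitions of a submodular function*, Linear Algebra Appl. 144 (1991).
- [Ru] D. Rudolph, *×2 and ×3 invariant measures and entropy*, Ergodic Theory Dynam. Systems 10 (1990).
- [St] C. L. Stewart, *On the representation of an integer in two different bases*, J. Reine Angew. Math. 319 (1980).
- [Wa] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.
- [We] O. Wesler, *An infinite packing theorem for spheres*, Proc. Amer. Math. Soc. 11 (1960).
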